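\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\ee}{\mathrm e}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\Pop}{Pop}
\title[The smallest sets with no unique sums]{The Asymptotic Size of the Smallest Set with No Unique Sums}
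\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B13, 11B34}
\keywords{Unique sums, representation functions, entropy, rectification, balanced sets}
\begin{document}
\begin{abstract}
Let $m(p)$ be the minimum size of a nonempty set $A\subseteq\F_p$ such that
no element of $A+A$ comes from just one unordered pair. We prove that
\[
 m(p)=(1+o(1))\frac{(\log p)^2}{2(\log3)^2}.
\]
This answers Problem~27 of Green's list with an asymptotic formula.
We also treat every fixed multiplicity $K\ge2$. The smallest nonempty set
all of whose sums have at least $K$ ordered representations has size
$(\log p)^{d+o(1)}$, where $d$ is the least integer with
$\binom{2d}{d}\ge K$. The exponent comes from an entropy inequality for
long sums. The asymptotic formula comes from a structure theorem, which
places a small set with no unique sums inside a sumset $C+C$ up to a
progression of negligible rank.
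\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Given $A\subseteq\F_p$ and $s\in\F_p$, let
\[
 r_A(s)=\#\{(a,b)\in A^2:a+b=s\}.
\]
Call a nonempty set $A$ \emph{$K$-rich} if $r_A(s)\ge K$ for all
$s\in A+A$. For primes $p\ge K$ put
\[
 m_K(p)=\min\{|A|:A\subseteq\F_p\text{ is $K$-rich}\}.
\]
When $p$ is odd, a set is $3$-rich exactly when each of its sums comes
from at least two unordered pairs, that is, when it has \emph{no unique
sums}. We write $m(p)=m_3(p)$.

The question of how fast $m(p)$ grows was raised by Kopparty and is
Problem~27 of Green~\cite{Green}. Bedert~\cite{Bedert} showed that
$m(p)/\log p\to\infty$ and $m(p)\ll(\log p)^2$. Cao and Yuan~\cite{CY}
improved both estimates, and Hou and Yang~\cite{HY} then found the correct
exponent. The lower bound of~\cite{HY} and the upper bound of~\cite{CY}
give
\begin{equation}\label{eq:known}
 2^{-80}\left(\frac{\log p}{\log\log p}\right)^2\le m(p)
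 \le(1+o(1))\frac{(\log p)^2}{2(\log3)^2}.
\end{equation}
Hou and Yang also refined the error term on the right, and asked whether
$m(p)\gg(\log p)^2$.

The problem for general $K$ goes back to Straus~\cite{Straus}, whose work
gives $m_2(p)=\Theta(\log p)$. {\L}uczak and Schoen~\cite{LS} constructed
$K$-rich sets of size $O_K((\log p)^{\lceil\log_2K\rceil})$. The lower bounds
in~\cite{Janczak,Rad} are at most linear in $\log p$ for fixed $K$, so they
are superseded in that range by~\eqref{eq:known}.

We show that the upper bound in~\eqref{eq:known} is sharp.

\begin{theorem}\label{thm:main}
For primes $p\to\infty$,
\[
 m(p)=(1+o(1))\frac{(\log p)^2}{2(\log3)^2}.
\]
\end{theorem}

The new assertion is the lower bound. The first half of its proof works for
all $K$, and shows that the exponent jumps at the central binomial
coefficients $2,6,20,70,\dots$.

\begin{theorem}\label{thm:K}
Fix $K\ge2$, and let $d$ be the least integer with $\binom{2d}d\ge K$. Then
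\[
 (\log p)^{d-o(1)}\le m_K(p)\le\left(\frac1{d!}+o(1)\right)(\log_2p)^d.
\]
\end{theorem}

Both lower bounds use compactness, and we obtain no rate for their error
terms.

\begin{corollary}\label{cor:six}
If $3\le K\le6$, then $m_K(p)=\Theta((\log p)^2)$.
\end{corollary}
\begin{proof}
We have $m_3(p)\le m_K(p)\le m_6(p)$. Apply Theorem~\ref{thm:main} on the
left and Theorem~\ref{thm:K} on the right.
\end{proof}

\subsection{Outline of the lower-bound arguments}
We first cover $A$ by translates of a progression of rank $o(\log p)$,
chosen so that a moderate enlargement saves almost no translates. Let $B$
be the set of centres, and suppose that $|B|=(\log p)^{\alpha+o(1)}$. An
entropy inequality shows that the sum of a random $m$-tuple from $B$ has,
in geometric mean, at most $m^{\alpha m}$ representations. It follows that
a term of a random representation depends, on average, on at most about
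$\alpha$ of the original coordinates. Different representations of a sum
of two such terms divide these coordinates in different ways. This is the
source of $\binom{2d}d$.

For $K=3$ and $\alpha=2$, each term depends on two coordinates, and the
dependence is additive. A sampling argument extends this from most of $B$
to all of $A$. We can then regard $A$ as the edge set of a graph on a set
$C$. If the graph is almost complete, then almost every vertex has a
relation $3x=u+v+w$, and a determinant gives
$|C|\ge(1-o(1))\log_3p$. Every other graph forces a larger set $A$.

Several ingredients have earlier sources. Passing to extreme elements after
a dilation goes back to Straus~\cite{Straus}, and Bedert~\cite{Bedert}
applied it to pairs of fibres. Determinants of additive relations are used
in~\cite{CY,HY}. We take from~\cite{HY} the idea of one random sample serving
many families of relations, and Lemma~\ref{lem:reduce} is a simplified
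version of a compression round in that paper. Lemma~\ref{lem:overlap} is an
entropy variant of Sanders's theorem on symmetry
sets~\cite[Proposition~4.1]{Sanders}. The use of definable sets in an
ultraproduct follows Hrushovski~\cite{Hrushovski}.

The following symbols keep their meaning throughout.
\[
\begin{array}{c|l}
\text{symbol}&\text{meaning}\\ \hline
L,\ \ell&\log p,\ \log\log p\\
n,\ n_0&\text{sizes of $A$ and of the set of centres $B$}\\
N&\text{size of the final vertex set $C$}\\
c&\text{the constant }10^{-6}.
\end{array}
\]

\subsection{Organization and notation}
Section~\ref{sec:covers} constructs $B$, and Section~\ref{sec:entropy}
proves the lower bound of Theorem~\ref{thm:K}. Section~\ref{sec:samples}
contains the structure theorem and Section~\ref{sec:rect} a rectification
criterion. They are combined in Section~\ref{sec:lower}.
Appendix~\ref{app:upper} gives the construction for Theorem~\ref{thm:K}.

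Logarithms without a base are natural. For a set $X$, the $k$-fold sumset
is $kX$. For $g\in\F_p$, let $\norm g$ be the distance from $g/p$ to $\Z$,
and put
\[
 \Bohr(X,\delta)=\{\xi\in\F_p:\norm{\xi x}\le\delta\text{ for all }x\in X\}.
\]
Entropy and mutual information are $\HH$ and $\II$.

We argue along a sequence of primes tending to infinity and fix a
nonprincipal ultrafilter on it. Limits and asymptotic notation refer to
this ultrafilter. A sequence of finite sets defines an \emph{internal} set
in the ultraproduct, and a sequence of probability measures defines a Loeb
measure. We use three standard facts; see~\cite{DGL}.
\begin{itemize}
\item An internal set covered by countably many internal sets is covered
by finitely many of them (\emph{saturation}).
\item A measurable set can be approximated from inside and outside by
internal sets, and differs from some internal set by a null set.
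\item Fubini's theorem holds for the Loeb measure of a product.
\end{itemize}
The words \emph{null}, \emph{almost every} and \emph{almost surely} refer
to Loeb measure.

\section{Stable covers and popular differences}\label{sec:covers}
We start with three elementary observations.

\step{The box principle.} Given $\Xi\subseteq\F_p$, elements $g_i\in\F_p$
and numbers $0<\delta_i<1$, at least $|\Xi|\prod_i\delta_i$ elements
$\xi\in\Xi-\Xi$ satisfy $\norm{\xi g_i}\le\delta_i$ for all $i$. To see this,
average over translates of a box in the torus and take differences.

\step{Rectification.} If $\xi\ne0$ and $\norm{\xi a}<1/4$ for all $a\in A$,
then $A$ is not $2$-rich. Indeed, twice the largest element of $\xi A$ has
only one representation.

\step{Pruning.} Call $t\in T$ \emph{$Q$-isolated} if $t-t'\notin Q$ for all
$t'\in T\setminus\{t\}$. If $Q=-Q\ni0$ and $k$ elements of $T$ are not
$Q$-isolated, then $T\subseteq T'+Q$ for some $T'\subseteq T$ with
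$|T'|\le|T|-k/2$. For this, join elements differing by a member of $Q$, and
delete the larger colour class of a spanning tree of each nontrivial
component.

\medskip
A \emph{progression} of \emph{rank} $|S|$ and \emph{height} $h\ge1$ is a set
\[
 Q(S,h)=\Bigl\{\sum_{s\in S}n_ss:n_s\in\Z,\ |n_s|\le h\Bigr\},
\]
given together with $S\subseteq\F_p$ and the integer $h$. Note that
$kQ(S,h)=Q(S,kh)$. An \emph{$(R,M)$-extension} of a progression $Q$ is a
progression containing $Q$ whose rank is larger by at most $R$ and whose
height is larger by a factor of at most $M$. A \emph{short extension} is an
$(L^{1-c/4},L^5)$-extension.

Let $A$ be $K$-rich, with $K\ge2$ fixed and $n=|A|\le L^{O(1)}$. Start with
$B=A$ and $Q_0=Q(\varnothing,1)$. Suppose that $A\subseteq B'+Q'$, where
$B'\subseteq B$, $|B'|\le(1-1/\ell)|B|$, and $Q'$ is an
$(L/\ell^{30},2\ee^{\ell^{10}})$-extension of $Q_0$. Then replace $(B,Q_0)$
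by $(B',Q')$. This process stops after $O(\ell^2)$ steps. Fix the final pair
and put $n_0=|B|$. Thus $B\subseteq A\subseteq B+Q_0$. Call a set
\emph{tame} if it lies in an $(L/\ell^{30},\ee^{\ell^{10}})$-extension
of $Q_0$.

\begin{lemma}[Stable cover]\label{lem:stable}
Let $Q$ be tame.
\begin{enumerate}
\item All but at most $2n_0/\ell$ elements of $B$ are $Q$-isolated.
\item In the box principle, the condition $\norm{\xi q}\le\ee^{-\ell^2}$
for all $q\in Q$ can be imposed at the cost of a factor $p^{-o(1)}$.
\item For all $x,y\in B$ there are $K$ pairs $(z_i,w_i)\in B^2$, with the
$z_i$ distinct and the $w_i$ distinct, such that
$x+y-z_i-w_i\in4n^2Q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) failed, pruning would give another step of the process. For (2),
note that $Q$ lies in a progression of rank $O(L/\ell^{28})$ and height
$\exp(O(\ell^{12}))$. Impose the conditions on its generators.

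For (3), choose $\xi\ne0$ with $\norm{\xi q}<n^{-2}$ on $2Q_0$. Start from
$s=x+y$. Suppose that $s=a+b=a'+b'$ are distinct representations in $A$
with $q=a-a'\in2Q_0$. Both $s+q=a+b'$ and $s-q=a'+b$ lie in $A+A$. Move to
the one for which $\xi s/p$ advances around the circle by a positive amount
less than $n^{-2}$. After $n^2$ moves we would have visited $n^2+1$ distinct
elements of $A+A$, so the walk stops earlier. At its end, take $K$
representations and replace each summand by an element of $B$ within $Q_0$
of it. The resulting pairs are as required.
\end{proof}

The \emph{overlap} of two random variables $U,U'$ is
$\sum_x\min\{\Pr(U=x),\Pr(U'=x)\}$.

\begin{lemma}[Large overlaps]\label{lem:overlap}
Let $U=Z+W$, where $W$ takes values in a progression $Q$, and let
$\delta>0$. There is a set $S$ with $|S|\le2\HH(Z)/\delta$ such that
$Q(S,1)+2Q$ contains every $g$ for which $U$ and $U+g$ have overlap at
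least $\delta$.
\end{lemma}
\begin{proof}
Among such $g$, take a maximal set $S=\{g_1,\dots,g_r\}$ such that the sums
of two distinct subsets never differ by an element of $2Q$. Maximality
gives the inclusion. Let $\epsilon_1,\dots,\epsilon_r$ be fair bits,
independent of each other and of $(Z,W)$, and put $V=U+\sum\epsilon_ig_i$.
The pair $(V,Z)$ determines $\epsilon$, so
\[
 \HH(Z)\ge\HH(\epsilon\mid V)
 \ge\sum_i\HH(\epsilon_i\mid U+\epsilon_ig_i)\ge r\delta\log2.
\]
The middle step conditions on the other bits. The last holds because the
binary entropy of $t$ is at least $2\log2\cdot\min\{t,1-t\}$.
\end{proof}

For a progression $Q$, let $B_g(Q)$ be the set of $2Q$-isolated $z\in B$
with $z-g\in B+Q$. Define
\[
 \Pop(Q)=\{g:|B_g(Q)|\ge L^{c-1}n_0\}.
\]

\begin{corollary}[Popular differences]\label{cor:pop}
If $Q$ has rank at most $L$, then $\Pop(Q)$ lies in an
$(L^{1-c/2},L^2)$-extension of $Q$.
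\end{corollary}
\begin{proof}
Let $Z$ be uniform on $B$. Independently, choose $W\in\lceil L\rceil Q$ with
independent uniform coefficients. For $q\in Q$, the overlap of $W$ and
$W+q$ is at least $1/2$. To each $z\in B_g(Q)$ assign $z'\in B$ with
$z-g-z'\in Q$. This map is injective by isolation. Hence $Z+W$ and $Z+W+g$
have overlap at least $|B_g(Q)|/(2n_0)$. Apply Lemma~\ref{lem:overlap}.
\end{proof}

\section{Entropy and supports}\label{sec:entropy}
Put
\[
 \alpha=\lim\frac{\log n_0}{\ell},\qquad
 \tQ=\lceil\ee^{\ell^2}\rceil Q_0,\qquad
 \Gamma_0=\bigcup_{j\ge1}\lceil L\rceil^jQ_0.
\]
The union is taken in the ultraproduct over ordinary integers $j$, so
$\Gamma_0$ is a subgroup contained in $\tQ$.

Fix $m\ge2$. Join two tuples in $B^m$ if their sums differ by an element of
$4n^2Q_0$, and let $[x]$ be the connected component, or \emph{class}, of $x$.
Sums within a class differ by elements of $4n^{m+2}Q_0\subseteq\Gamma_0$.
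Classes are invariant under permuting coordinates. Appending a common
coordinate to two tuples in one class gives two tuples in one class.

\begin{proposition}[Class sizes]\label{prop:classes}
If $X$ is uniform on $B^m$, then $[X]$ is almost surely finite, and its
size satisfies $\E\log|[X]|\le\alpha m\log m$ with respect to Loeb measure.
\end{proposition}
\begin{proof}
Fix an integer $t$. Divide each class of size at least $t$ into parts with
sizes in $[t,2t)$, and keep the smaller classes whole. Let $\Pi$ be the part
containing $X$. Then $\HH(X\mid\Pi)\ge\E\log\min\{|[X]|,t\}$. By monotone
convergence it is enough to prove
$\HH(X\mid\Pi)\le\alpha m\log m+o(1)$.

Choose $W\in\tQ$ with independent uniform coefficients. Let $U_k$ be a sum
of $k$ copies of $W$ and $k-1$ uniform elements of $B$, all independent of
each other and of $X$. Put
\[
 \iota(k)=\II(X_1;X_1+U_k)\in[0,\log n_0].
\]
For $k\le L/\ell^{40}$, add an independent copy of $U_k$ to each $X_j$,
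obtaining $Y=(Y_1,\dots,Y_m)$. Let $V=\sum Y_j$. We claim that, uniformly
in $k$,
\begin{equation}\label{eq:two}
 \II(X;V\mid\Pi)=o(1),\qquad\HH(X\mid\Pi,Y)=o(1).
\end{equation}

A shift by an element of $4n^{m+2}Q_0$ changes the law of $W$ by $o(1)$ in
total variation. So the fewer than $2t$ tuples in a part induce laws of $V$
within $o(1)$ of one another. This gives the first estimate.

For the second, Lemma~\ref{lem:overlap} shows that the shifts of $U_k$ with
overlap at least $1/\ell$ form a tame set. With probability $1-o(1)$, every
$X_j$ is isolated with respect to that set. For such a value $x$ of $X$ and
any $x'\ne x$, the laws of $Y$ given $x$ and given $x'$ have overlap at most
$1/\ell$, as this already holds in a coordinate where $x$ and $x'$ differ.
The maximum-likelihood guess for $X$ within $\Pi$ is therefore wrong with
probability at most $2t/\ell+o(1)$. Fano's inequality
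completes~\eqref{eq:two}.

The $X_j$ are independent and $\II(X_j;V)=\iota(mk)$. Hence
\begin{align*}
 m\,\iota(mk)\le\II(X;V)&\le\II(\Pi;Y)+o(1)\\
 &=\II(X;Y)-\II(X;Y\mid\Pi)+o(1)\\
 &=m\,\iota(k)-\HH(X\mid\Pi)+o(1).
\end{align*}
Average this over $k=1,m,m^2,\dots$ up to $L/\ell^{40}$. There are
$(1-o(1))\ell/\log m$ values, and the differences of $\iota$ telescope to at
most $\log n_0$. The required bound follows.
\end{proof}

We next say what it means for an element to depend on a coordinate of $X$.
Fix a countable first-order language for the fields $\F_p$. It contains the
additive group operations, a linear order, and predicates for $B$, $\tQ$,
the progressions $\lceil L\rceil^jQ_0$, the class relations, and the sets
$B^\circ$ and $E_0$ introduced below. (Those two sets do not depend on the
language or on $X$.) Close the language under the quantifiers ``there are at
least $qL^rn_0^k$ tuples such that'', for rational $q,r$ and integer $k$.
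Because of the order, each element of a finite definable set is definable
over the same parameters.

For $I\subseteq[m]=\{1,\dots,m\}$, write $X_I=(X_i)_{i\in I}$. Let $G_I$ be
the sum of $\Gamma_0$ and the group of elements definable over $X_I$.

\begin{lemma}[Supports]\label{lem:support}
Almost surely $G_I\cap G_J=G_{I\cap J}$ for all $I,J\subseteq[m]$.
\end{lemma}
\begin{proof}
By countability we may fix definable functions $f(X_I)$ and $f'(X_J)$ and a
progression $Q=\lceil L\rceil^jQ_0$. For an integer $t$, consider
\[
 D_t=\{g:\Pr(f\in g+Q\mid X_{I\cap J})\ge1/t\}.
\]
This set is definable over $X_{I\cap J}$. Using the order, choose greedily a
maximal subset with no difference of distinct elements in $2Q$. It has at
most $t$ elements, so $D_t\subseteq G_{I\cap J}$. Given $X_{I\cap J}$, the
variables $f,f'$ are independent. Thus $\Pr(f-f'\in Q,\ f'\notin D_t)\le1/t$.
Let $t\to\infty$.
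\end{proof}

Each $g\in G_{[m]}$ therefore has a least set $I=\supp g$ with $g\in G_I$.
Given $X$, let $Z$ be uniform in $[X]$. Then $Z$ is uniform on $B^m$, and the
law of $(X,Z)$ is invariant under permuting either tuple. Since $[X]$ is
almost surely finite, $\supp Z_j$ is almost surely defined. The next lemma is
an entropy analogue of the Margulis--Russo formula.

\begin{lemma}[Mean support]\label{lem:mean}
We have $\liminf_{m\to\infty}\E|\supp Z_1|\le\alpha$.
\end{lemma}
\begin{proof}
Let $\nu_x(b)$ be the proportion of tuples in $[x]$ that begin with $b$.
Define the Loeb expectations $h_m=\E\log|[X]|$ and
$g_m=-\E\log\nu_X(X_1)$, so $0\le g_m\le h_m$. At least $|[x_2,\dots,x_m]|$
tuples in $[x]$ begin with $x_1$. Hence
\begin{equation}\label{eq:hg}
 h_m\ge h_{m-1}+g_m\qquad(m\ge3).
\end{equation}

Put $X'=(X_1,\dots,X_{m-1})$ and $R=\nu_X(X_1)/\nu_{X'}(X_1)$. Given $[X']$
and $X_m$, the class $[X]$ is determined and $X_1$ has law $\nu_{X'}$. For
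each prime we therefore have $\E R=\Pr(\nu_{X'}(Z_1)>0)$. As $R\ge0$, its
Loeb expectation is at most the limit of these numbers. If $[X']$ is finite
and $\nu_{X'}(Z_1)>0$, then $m\notin\supp Z_1$. Consequently
\[
 g_m-g_{m-1}=-\E\log R\ge1-\E R\ge\Pr(m\in\supp Z_1)
 =\frac{\E|\supp Z_1|}m.
\]
If the lemma were false, then $g_m\ge\alpha'\log m-O(1)$ for some
$\alpha'>\alpha$. By~\eqref{eq:hg}, $h_m\ge\alpha'm\log m-O(m)$, contrary to
Proposition~\ref{prop:classes}.
\end{proof}

Let $B^\circ$ consist of the elements of $B$ that are isolated with respect
to the tame set $\Pop(\tQ)+2\tQ$. Its complement is null. Since
$0\in\Pop(\tQ)$, its elements are $2\tQ$-isolated. Call a subset of $B$
\emph{$I$-sparse} if it is definable over $X_I$ and has at most $L^{-c}n_0$
elements.

\begin{lemma}[Sparse sets]\label{lem:sparse}
Almost surely, for each $I$, there are at most $\alpha|I|/c$ indices $j$ such
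that $Z_j$ lies in some $I$-sparse set. If $z\in B^\circ$ lies in no
$I$-sparse set, then $z$ is $G_I$-isolated in $B$.
\end{lemma}
\begin{proof}
Fix $k$ indices and $k$ formulas. The $Z_j$ are independent and uniform. A
union bound over the values of $X_I$ shows that these formulas define sparse
sets containing the respective $Z_j$ with probability at most
$n_0^{|I|}L^{-ck}$. This is $o(1)$ when $k>\alpha|I|/c$.

Now let $z'\in B\setminus\{z\}$ and $z-z'\in g+\Gamma_0$, with $g$ definable
over $X_I$. As $z\in B^\circ$, we have $g\notin\Pop(\tQ)$. Thus $B_g(\tQ)$ is
an $I$-sparse set containing $z$.
\end{proof}

\begin{proposition}[Partitions of supports]\label{prop:partition}
There is an integer $d\le\alpha$ with $K\le\binom{2d}d$. Moreover, for a
sequence of values of $m$ there are random sets $H\subseteq[m]$ such that,
with $\tau(g)=\supp g\setminus H$, the following hold.
\begin{enumerate}
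\item The variables $|\tau(Z_1)|$ and $|\tau(Z_2)|$ have the same law. It
converges to a law with mean at most $\alpha$ and least value $d$.
\item With probability tending to one, every pair $(z,w)\in[Z_1,Z_2]$ is
\emph{good}. This means that $z,w\in B^\circ$, that $\tau(z)$ and $\tau(w)$
are disjoint and have size at least $d$, and that $z$ lies in no
$(H\cup\supp w)$-sparse set.
\item When all these pairs are good, each gives a partition
$\tau(z)\sqcup\tau(w)$ of $\tau(Z_1+Z_2)$, and $\tau(z)$ determines $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $P_j=\supp Z_j$. For small $\varepsilon>0$, choose
$m\ge\varepsilon^{-2}$ with $\E|P_1|\le\alpha+\varepsilon$. The numbers
$a_t=\E|P_1\setminus(P_3\cup\dots\cup P_{t+2})|$ decrease from
$a_0\le\alpha+1$. Choose $t\le(\alpha+1)/\varepsilon$ with
$a_t-a_{t+1}\le\varepsilon$, and put $H=P_3\cup\dots\cup P_{t+2}$. By
exchangeability,
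\[
 \E|\tau(Z_1)\cap\tau(Z_2)|=a_t-a_{t+1}\le\varepsilon.
\]
Let $\varepsilon\to0$ along a sequence for which the law of $|\tau(Z_1)|$
converges. This defines $d$ and gives (1).

By Lemma~\ref{lem:sparse} and the exchangeability of $Z_1,Z_{t+3},\dots,Z_m$,
the probability that $Z_1$ lies in an $(H\cup P_2)$-sparse set is at most
\[
 \frac{\alpha\,\E|H\cup P_2|}{c(m-t-1)}=O(\varepsilon).
\]
Thus $(Z_1,Z_2)$ is bad with a probability $\eta$ that tends to zero. Given
$X,Z_3,\dots,Z_m$ and its own class, this pair is uniform in that class. For
any $k$, the probability that the class contains a bad pair is therefore at
most $k\eta+\Pr(|[Z_1,Z_2]|>k)$. The last term does not depend on $m$ and
tends to zero as $k\to\infty$. This proves (2).

The support of each of $z$, $w$, $z+w$ lies in the union of the other two.
For a good pair it follows that
$\tau(z)\sqcup\tau(w)=\tau(z+w)=\tau(Z_1+Z_2)$. If a second good pair
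$(z',w')$ has $\tau(z')=\tau(z)$, then $\tau(w')=\tau(w)$. Since
$z-z'\in w'-w+\Gamma_0$,
\[
 z-z'\in G_{H\cup\tau(z)}\cap G_{H\cup\tau(w)}=G_H.
\]
Lemma~\ref{lem:sparse} gives $z=z'$, proving (3).

Finally, the $m-t$ events $|\tau(Z_j)|=d$ with $j\notin\{3,\dots,t+2\}$ are
exchangeable. Their probability $q$ is bounded away from zero. By
Cauchy--Schwarz, the first two occur together with probability at least
$q^2-1/(m-t-1)$. So for large $m$ there is an outcome in which all pairs are
good and $|\tau(Z_1+Z_2)|=2d$. Every $\tau(z)$ is then a $d$-element subset
of this set. By Lemma~\ref{lem:stable}(3), at least $K$ values of $z$ occur.
Hence $K\le\binom{2d}d$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:K}]
Otherwise there are $K$-rich sets of size at most $L^{d-\varepsilon}$ for a
fixed $\varepsilon>0$ and infinitely many primes. For these sets
$\alpha<d$, so Proposition~\ref{prop:partition} gives
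$K\le\binom{2d-2}{d-1}$. This contradicts the choice of $d$.
\end{proof}

\section{Shared samples and two-term covers}\label{sec:samples}
In this section $K=3$ and $n\le L^2$. Proposition~\ref{prop:partition} then
forces $d=\alpha=2$. In particular $n_0=L^{2-o(1)}$.

\begin{proposition}[Almost complete cover]\label{prop:almost}
There is a set $C_0\ni0$ with $|C_0|\le L^{1+4c}$ such that $2C_0+\tQ$
contains all but $o(n_0)$ elements of $B$.
\end{proposition}
\begin{proof}
As long as possible, remove from $B$ a set $2F+\tQ$, with
$|F|\le2L^{1+2c}$, that contains more than $L^{-c}n_0$ of the remaining
elements. Let $C_0$ be the union of $\{0\}$ and the sets $F$ used. It has the
required size. We must show that the remainder $E_0$ is null.

\step{A rectangle claim.} Fix $m$, a set $H\subseteq[m]$, and distinct
indices $i,j,k,l\notin H$. We claim that the following holds almost surely.
Suppose that $b_{ij},b_{kl},b_{ik},b_{jl}\in B^\circ$ satisfy
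\[
 b_{rs}\in G_{H\cup\{r,s\}},\qquad
 b_{ij}+b_{kl}-b_{ik}-b_{jl}\in\Gamma_0,\qquad
 b_{kl}\notin G_{H\cup\{l\}}.
\]
Then $b_{ij}$ lies in a set of size at most $L^{1+2c}$ that is definable over
$X_{H\cup\{j\}}$.

By isolation, each $b_{rs}$ is itself definable over $X_{H\cup\{r,s\}}$. We
may thus treat the four elements as fixed definable functions, and replace
$\Gamma_0$ by a fixed $Q=\lceil L\rceil^eQ_0$. Let $F$ be the set of values
that $b_{ij}$ takes with probability at least $L^{-1-2c}$, given
$X_{H\cup\{j\}}$. Condition on $X_{H\cup\{j,l\}}$. Join a value of $X_i$ to a
value of $X_k$ if the four elements lie in $B^\circ$, their signed sum lies
in $Q$, and $b_{ij}\notin F$.

Consider two values of $X_k$ that have a common neighbour and give different
elements $b_{kl}$, $b'_{kl}$. Then $g=b_{kl}-b'_{kl}\notin\Pop(\tQ)$. At every
common neighbour we have $b_{ik}\in B_g(\tQ)$, and $b_{ik}$ determines
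$b_{ij}$ by isolation. So $b_{ij}$ takes at most $L^{1+c}$ values there, all
outside $F$. The common neighbourhood therefore has density at most $L^{-c}$.

It follows that, for fixed $t$, fewer than $2t$ values of $b_{kl}$ occur at
vertices whose neighbourhoods have density at least $1/t$. These values form
a finite set definable over $X_{H\cup\{j,l\}}$. The edges at all other
vertices have density at most $1/t$. Hence almost surely, if $(X_i,X_k)$ is
an edge, then $b_{kl}$ lies in
$G_{H\cup\{j,l\}}\cap G_{H\cup\{k,l\}}=G_{H\cup\{l\}}$. This proves the
claim.

\step{The remainder is null.} The limit law in
Proposition~\ref{prop:partition} is concentrated at $2$. With probability
tending to one, $[Z_1,Z_2]$ therefore gives at least three ordered partitions
of a four-element set into two pairs. So for some $(z,w)$ in this class, and
suitable names for the indices,
\[
 \tau(Z_1)=\{i,j\},\quad\tau(Z_2)=\{k,l\},\quad
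 \tau(z)=\{i,k\},\quad\tau(w)=\{j,l\}.
\]
Apply the claim to $z$ and to $w$, permuting the indices. Both elements lie
in sets of size at most $L^{1+2c}$ definable over $X_I$, where
$I=H\cup\supp Z_2$. Now $Z_2$ is definable over $X_I$, and
$Z_1\in z+(w-Z_2)+\tQ$. Thus $Z_1\in2F+\tQ$ for a set $F$ of size at most
$2L^{1+2c}$ definable over $X_I$. By construction $E_0\cap(2F+\tQ)$ is
$I$-sparse. Since $(Z_1,Z_2)$ is good, $Z_1\notin E_0$. This has probability
tending to one and $Z_1$ is uniform on $B$, so $E_0$ is null.
\end{proof}

The next lemma shortens many relations at once, by adjoining one small sample
to the generators of a progression.

\begin{lemma}[Shared sample]\label{lem:sample}
Fix $h$. Let $|V|\le L^{O(1)}$ and $0<\theta<1$, and consider $L^{O(1)}$
families $\mathcal H\subseteq V^h$. There are a set $S\subseteq V$ with
$|S|\le2h\theta|V|$ and sets $D_{\mathcal H}\subseteq V$ of size at most
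$\theta^{-h^2}\ell^{O(1)}$ with the following property. For every
$u\in\mathcal H$ there is $u'\in\mathcal H$ such that, for each $i$, either
$u'_i=u_i\in D_{\mathcal H}$ or $u'_i\in S$.
\end{lemma}
\begin{proof}
Regard tuples as $h$-element subsets of $[h]\times V$, and put
$r=\lceil\theta^{-h}\ell^2\rceil$. In each family, repeatedly replace $r$ sets
of equal size that form a sunflower by their kernel. By the Erd\H os--Rado
lemma~\cite{ER}, at most $k!r^k$ sets of size $k$ remain. Let
$D_{\mathcal H}$ consist of the elements of $V$ occurring in them. Every
original tuple contains a remaining set.

Sample the points of $[h]\times V$ independently with probability $\theta$.
Each of the $L^{O(1)}$ sunflowers used has a fully sampled petal with
probability at least $1-\ee^{-\ell^2}$. Choose an outcome in which all of
them do and the sample has size at most $2h\theta|V|$. Let $S$ be its
projection to $V$. By induction on the replacements, every kernel can be
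completed to an original tuple by sampled points.
\end{proof}

\begin{theorem}[Two-term cover]\label{thm:cover}
There is a set $C\ni0$ with $|C|\le L^{1+201c}$ such that
$A\subseteq2C+Q$, where $Q$ is obtained from $2\tQ$ by $O(\ell)$ short
extensions.
\end{theorem}
\begin{proof}
We maintain
\[
 A\subseteq(2C\cup E)+Q,\qquad C_0\subseteq C,\qquad E\subseteq E_0,
\]
starting from $(C_0,E_0,2\tQ)$. Each round will remove at least an eighth of
$E$, add at most $2L^{1+200c}$ elements to $C$, and make one short extension.
After $O(\ell)$ rounds $E$ is empty. All progressions that occur are tame.

\step{Step 1: two types of relations.} Let $\Sigma$ be the set of
$8Q$-isolated elements of $B$ outside $E_0$. Then $|\Sigma|=(1-o(1))n_0$, and
each translate of $4Q$ contains at most one element of $\Sigma$. For each
$\sigma\in\Sigma$ fix $x,y\in C_0$ with $\sigma\in x+y+Q$. We claim that all
but $o(|E|n_0)$ pairs $(e,\sigma)\in E\times\Sigma$ satisfy one of
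\begin{align}
 e+\sigma&\in4C+3Q,\label{eq:typeI}\\
 e+\sigma&\in e'+\sigma'+4Q\quad\text{for some }e'\in E\setminus\{e\},\
 \sigma'\in\Sigma.\label{eq:typeII}
\end{align}
Lemma~\ref{lem:stable}(3) gives $z,w\in B\setminus\{\sigma\}$ with
$e+\sigma\in z+w+Q$. If both lie in $2C+Q$, we have~\eqref{eq:typeI}.
Otherwise, after interchanging them, $e+\sigma\in e'+w+2Q$ with $e'\in E$. If
$w\in\Sigma$, then $e'\ne e$ by isolation, and we have~\eqref{eq:typeII}. Only
$o(|E|n_0)$ targets $(e',w)$ have $w\notin\Sigma$. Two pairs with the same
target have different first entries, so both satisfy~\eqref{eq:typeII}. This
proves the claim.

Consequently, at least half of the elements $e\in E$ satisfy one of the two
relations for at least $n_0/3$ values of $\sigma$.

\step{Step 2: the first type.} Apply Lemma~\ref{lem:sample}, with
$\theta=L^{-202c}$, to the families
\[
 \mathcal H_e=\{(x,y,u_1,\dots,u_4)\in C^6:e+x+y-\textstyle\sum u_i\in4Q\}.
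\]
We obtain $|S|=O(L^{1-c})$ and $|D_e|\le L^{1/100}$. Choose a tuple for each
$\sigma$ satisfying~\eqref{eq:typeI}. The number of $\sigma$ for which $D_e$
contains $x$, or $y$, or three of the $u_i$, is
$O(|D_e|^3|C|)=o(n_0)$. Any other $\sigma$ gives a tuple in which all entries
but at most two of the $u_i$ can be replaced by elements of $S$. So if $e$ has
$n_0/3$ relations of this type, then
\[
 e\in2C+4Q+Q(S,6).
\]

\step{Step 3: the second type.} Suppose that $e$ has $n_0/3$ relations
\eqref{eq:typeII}, and choose $(e',\sigma')$ for each $\sigma$. If one $e'$ or
one $\sigma'$ is chosen $L^{1+c}$ times, then $e'-e$ or $\sigma'-e$,
respectively, lies in $\Pop(4Q)$. Set these $e$ aside.

Choose $T\subseteq E$ at random, with inclusion probability $L^{200c-1}$. For
each remaining $e$, the number of $\sigma$ with $e'\in T$ is a sum of
independent variables in $[0,L^{1+c}]$ with mean at least $L^{1+200c-o(1)}$.
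By the Chernoff and Markov inequalities, we can arrange that all these numbers
exceed $L^{1+199c}$ and that $|T|\le2L^{1+200c}$.

Apply Lemma~\ref{lem:sample}, with $\theta=L^{-5c}$, to
\[
 \mathcal H'_e=\{(x,y,x',y')\in C_0^4:e+x+y-x'-y'\in T+6Q\}.
\]
We obtain $|S'|=O(L^{1-c})$ and $|D'_e|\le L^{81c}$. Each $\sigma$ with
$e'\in T$ gives a tuple, from the decompositions of $\sigma$ and $\sigma'$. At
most $2L^{1+85c}$ of these $\sigma$ have $x$ or $y$ in $D'_e$. At most
$|D'_e|^2L^{1+c}\le L^{1+163c}$ have both $x'$ and $y'$ in $D'_e$. Some
$\sigma$ remains, and it gives
\[
 e\in T+C_0+6Q+Q(S',4).
\]

\step{Step 4: the new state.} Put $C'=C\cup T$. By Corollary~\ref{cor:pop},
some $(2L^{1-c/2},L^3)$-extension $Q'$ of $Q$ contains
$\Pop(4Q)+6Q+Q(S\cup S',6)$. At least half of the elements of $E$ either lie
in $2C'+Q'$ or are not $Q'$-isolated in $E$. If a quarter of $E$ is of the
first kind, delete those elements. Otherwise prune $E$. In both cases at least
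$|E|/8$ elements disappear, and the cover holds with $C'$ and $2Q'$.
\end{proof}

\section{Rectification of few translates}\label{sec:rect}
A $3$-rich set cannot be dilated into a short interval. We need the stronger
fact that it cannot be covered by $O(L)$ translates of a set that has many
very short dilates.

\begin{lemma}[One reduction]\label{lem:reduce}
Let $A\subseteq T+X$ be $3$-rich, where $X=-X\ni0$ and
$\Bohr(X,1/10)\ne\{0\}$. Then $A\subseteq T'+5X+2S$, where $|T'|\le7|T|/8$,
$S=-S\ni0$ and $|S|=O(|T|^{3/4})$.
\end{lemma}
\begin{proof}
Dilate so that $X\subseteq[-p/10,p/10]$. Partition $A$ into sets
$A_t\subseteq t+X$, discarding those $t$ for which $A_t$ is empty. For
$x,y\in T$, the sum of the rightmost elements of $A_x$ and $A_y$ has just one
representation in $A_x\times A_y$ and one in $A_y\times A_x$. A third
representation gives $z,w\in T$ with
\[
 x+y-z-w\in4X,\qquad(z,w)\ne(x,y),(y,x).
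\]
By pruning, it suffices to find $S$ such that $|T|/4$ elements of $T$ are not
$(4X+2S)$-isolated. We may assume that the set $T_0$ of $4X$-isolated elements
has size at least $|T|/2$. For $x,y\in T_0$ we have $w\ne x,y$.

Suppose that for some $x\in T_0$, the element $z$ takes at most $|T|^{1/2}$
values as $y$ ranges over $T_0$. Put $x$ and these values in $S$, with their
negatives and $0$. Then no $y\in T_0$ is isolated.

Otherwise each $x\in T_0$ has at least $|T|^{1/2}$ pairs $(y,z)$ with distinct
first entries and distinct second entries. Take two independent samples of
$T$, with inclusion probability $|T|^{-1/4}$. With probability at least
$1-1/\ee$, one of these pairs has $y$ in the first sample and $z$ in the
second. Since $2/\ee+1/4<1$, Markov's inequality gives samples of total size
at most $8|T|^{3/4}$ that serve half of the $x\in T_0$. Put them in $S$, again
with negatives and $0$.
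\end{proof}

\begin{proposition}[Few translates]\label{prop:translates}
For each $0<\varepsilon<1$ there is $\gamma>0$ such that the following holds
for large $p$. If $A\subseteq T+X$ is $3$-rich, $|T|\le ML$ and
$2\le M\le L^{1/10}$, then
\[
 |\Bohr(X,M^{-\gamma})|\le p^\varepsilon.
\]
\end{proposition}
\begin{proof}
We may assume $X=-X\ni0$. Take $j=O_\varepsilon(\log M)$ with
$(7/8)^jM\le\varepsilon/10$, and $\gamma$ with $M^{-\gamma}\le7^{-j}/20$.
Suppose that $\Xi=\Bohr(X,M^{-\gamma})$ has more than $p^\varepsilon$
elements. For $i\le j$ we construct covers
\[
 A\subseteq T_i+7^i(X\cup S_i),\qquad|T_i|\le(7/8)^i|T|,\qquad
 |S_i|\le iL^{9/10},
\]
with $S_i$ symmetric. Given the $i$th cover, the box principle supplies
$p^{\varepsilon-o(1)}$ elements $\xi\in\Xi-\Xi$ with
$\norm{\xi g}\le7^{-j}/10$ on $X\cup S_i$. So Lemma~\ref{lem:reduce} gives the
next cover. For $i=j$ we can also require $\norm{\xi t}\le1/10$ on $T_j$,
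since $10^{|T_j|}\le p^{\varepsilon/4}$. Some $\xi\ne0$ then has
$\norm{\xi a}\le1/5$ on $A$, which is impossible.
\end{proof}

\section{Proof of the asymptotic formula}\label{sec:lower}
By~\eqref{eq:known}, it suffices to consider a sequence of $3$-rich sets with
$n\le L^2$ and to prove
\begin{equation}\label{eq:goal}
 \lim\frac n{L^2}\ge\frac1{2(\log3)^2}=0.4142\ldots.
\end{equation}

\subsection{The graph}
Start with the pair $(C,Q)$ from Theorem~\ref{thm:cover}. Replace it by
$(C',Q')$ whenever $A\subseteq2C'+Q'$, where $0\in C'\subseteq C$,
$|C'|\le(1-1/\ell)|C|$, and $Q'$ is an $(L/\ell^{40},\ee^{\ell^2})$-extension
of $Q$. After $O(\ell^2)$ steps we reach a final pair $(C,Q_1)$. Put $N=|C|$.
Lemma~\ref{lem:stable}(1) gives $n_0\le(1+o(1))N^2$, so
\[
 L^{1-o(1)}\le N\le L^{1+201c}.
\]

For $j\le\ell$ in turn, apply Lemma~\ref{lem:sample}, with
$\theta=L^{-202c}$, to the families
\[
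 \{(x,y,u_1,\dots,u_4)\in C^6:g+x+y-\textstyle\sum u_i\in Q_j\}
 \qquad(g\in3C).
\]
Let $S_j$ be the sample. Choose a short extension $Q_{j+1}$ of $Q_j$ that
contains $\lceil L\rceil Q_j$, $Q_j+Q(S_j,6)$ and $\{g:jg\in Q_j\}$. The last
inclusion is arranged by dividing the generators by $j$. Let $D(g)$ be the
union over $j\le\ell$ of the sets attached to $g$ by the lemma. Then
$|D(g)|\le L^{1/100}$. If $x,y\in\{0\}\cup(C\setminus D(g))$ and
$g+x+y-\sum u_i\in Q_j$, there is $J\subseteq[4]$ with
\begin{equation}\label{eq:kernel}
 u_i\in D(g)\quad(i\in J),\qquad g-\sum_{i\in J}u_i\in Q_{j+1}.
\end{equation}
All these progressions are tame, and they stay tame when $L^{1/2}$ further
generators are adjoined.

In the ultraproduct, let $\Gamma$ be the union of the $Q_j$ over ordinary
integers $j$. It is a subgroup, and the quotient by it is torsion-free. Write
$\equiv$ for congruence modulo $\Gamma$, and $\lambda$ for the uniform Loeb
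measure on $C$. Saturation and the choice of $C$ show that, for internal
$C'$ with $0\in C'\subseteq C$,
\begin{equation}\label{eq:minimal}
 A\subseteq2C'+\Gamma\quad\Longrightarrow\quad\lambda(C')=1.
\end{equation}
By pruning, almost every element of $C$ is $\Gamma$-isolated in $C$. Also,
almost every element of $B$ is $\Gamma$-isolated in $B$. From now on we call
such elements simply \emph{isolated}.

Define a graph on $C$, with loops allowed, by
\[
 u\sim v\quad\Longleftrightarrow\quad u+v\in A+\Gamma.
\]
Let $\rho$ be the measure of its set of ordered edges. A measurable set
$I\subseteq C$ is \emph{independent} if the edges in $I^2$ form a null set.

Say that $x\in C$ is \emph{free over} $g\in3C$ if $x\notin D(g)\cup\Gamma$.
Almost every $x$ is free over any given $g$. Padding with zeros
in~\eqref{eq:kernel} gives the following rule.

\step{Splitting rule.} If $x$ is free over $g$ and
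$g+x\equiv u_1+\dots+u_k$, with $k\le4$ and $u_i\in C$, then the $u_i$ can be
divided into a group with sum $\equiv g$ and a nonempty group with sum
$\equiv x$.

\medskip
In particular, suppose that $u\not\equiv0$ and $v$ is free over $u$. Then
$u+v$ has only one decomposition into two elements of $C$, up to order and
congruence. So for internal $B'\subseteq B$, the pairs with sum in
$B'+\Gamma$ have measure at most $\lim2|B'|/N^2$. Taking $B'=B$ gives
\begin{equation}\label{eq:count}
 n\ge n_0\ge(\rho/2-o(1))N^2.
\end{equation}

Choose internally, for each $\sigma\in B$, a decomposition
$\sigma\equiv x_\sigma+y_\sigma$ with $x_\sigma,y_\sigma\in C$. The results
below hold for any such choice. Distinct isolated elements have distinct
decompositions, and $NL^{1/100}=o(n_0)$. Moreover $C+\Gamma$ meets $B$ in a
null set. Thus, for each $g\in2C$ and almost every $\sigma$, both $x_\sigma$
and $y_\sigma$ are free over $g$, and $y_\sigma$ is free over $g+x_\sigma$.

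If $a\in A+\Gamma$ and $\sigma\in B$ is isolated, then
Lemma~\ref{lem:stable}(3) gives a \emph{repair}
\begin{equation}\label{eq:repair}
 a+\sigma\equiv(u_1+u_2)+(u_3+u_4),\qquad u_i\in C,
\end{equation}
in which each bracket is congruent to an element of $B\setminus\{\sigma\}$.
In particular $u_1\sim u_2$, $u_3\sim u_4$, and neither bracket is congruent
to $\sigma$.

\begin{lemma}[Switching]\label{lem:switch}\leavevmode
\begin{enumerate}
\item Let $u\sim v$, where $u\not\equiv0$ and $v$ is free over $u$. For almost
every $\sigma$, either $u\sim x_\sigma$ and $v\sim y_\sigma$, or
$u\sim y_\sigma$ and $v\sim x_\sigma$.
\item Let $a\in A$. For almost every $\sigma$, every repair has a set
$J\subseteq[4]$ with $a\equiv\sum_{i\in J}u_i$. It contains at most one index
from each bracket, and for $i\in J$ the other term of that bracket is free
over $u_i$.
\item For almost every $(u,\sigma)\in C\times B$, we have $u\sim x_\sigma$ or
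$u\sim y_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take a repair of $(u+v)+\sigma$ and split off $y_\sigma$, $x_\sigma$
and $v$ in turn. The remaining group is nonempty because $u\not\equiv0$. So
the four terms are congruent to $u,v,x_\sigma,y_\sigma$, and the last two lie
in different brackets.

For (2), take $g\in2C$ with $g\equiv a$, and obtain $J$
from~\eqref{eq:kernel}. Let $\Delta$ be the union of $\{g\}$, $D(g)$ and the
sets $D(u)$ for $u\in D(g)$. Almost every $\sigma$ is
$(\Gamma+Q(\Delta,3))$-isolated. Suppose that $1\in J$ and
$u_2\in\Delta\cup\Gamma$. Then $\sigma-(u_3+u_4)\equiv u_1+u_2-g$ contradicts
this isolation. Hence $2\notin J$ and $u_2$ is free over $u_1$. The other
indices are treated in the same way.

For (3), fix $\varepsilon>0$. Let $R_j$ consist of $0$ and those $u\in C$ for
which $u+x_\sigma$ or $u+y_\sigma$ lies in $A+Q_j$ for at least
$(1-\varepsilon)n_0$ values of $\sigma$. By (1) and (2), $A$ is covered by the
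increasing sets $2R_j+Q_j$. By saturation and~\eqref{eq:minimal},
$\lambda(R_j)=1$ for some $j$. Let $\varepsilon\to0$.
\end{proof}

\begin{lemma}[Vertex cover]\label{lem:vertex}
Let $I\subseteq C$ be internal and independent. Suppose that on some set
$\Sigma\subseteq B$ of positive measure, $x_\sigma$ lies in $I$ and has a law
absolutely continuous with respect to $\lambda$. Put
\[
 V_j=\{0\}\cup\{u\in C:u+x\in B+Q_j\text{ for at least }N/j
 \text{ elements }x\in I\}.
\]
Then $A\subseteq C+V_j+Q_j$ for some $j$.
\end{lemma}
\begin{proof}
By saturation it suffices to find $j$ for each $a\in A\setminus(C+\Gamma)$.
For almost every $\sigma\in\Sigma$, the neighbourhood of $x_\sigma$ in $I$ is
null and Lemma~\ref{lem:switch}(2) applies. Since $a\notin C+\Gamma$, we may
take $J=\{1,3\}$, and $u_1,u_3\not\equiv0$. Then $\sigma\equiv u_2+u_4$. By
uniqueness of the decomposition we may assume $u_2\equiv x_\sigma$.

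Apply Lemma~\ref{lem:switch}(1) to $u_1\sim u_2$. For almost every
$\sigma'\in\Sigma$, the vertex $x_{\sigma'}$ is not adjacent to $u_2$, so it
is adjacent to $u_1$. Thus $u_1$ has a neighbourhood of positive measure in
$I$, and lies in some $V_j$. As $a\equiv u_1+u_3$, we are done.
\end{proof}

A \emph{$k$-relation for $x$ in $Y$} is a congruence
$kx\equiv u_1+\dots+u_k$ in which the $u_i\in Y$ are not all equal to $x$.

\begin{lemma}[Relations detect the prime]\label{lem:det}
Let $N=O(L)$ and $k\in\{2,3\}$. Let $Y\subseteq C$ be internal, with
$A\subseteq C+Y+\Gamma$. If $\lambda$-almost every $x\in Y$ has a $k$-relation
in $Y$, then $|Y|\log k\ge(1-o(1))L$.
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<1$. Proposition~\ref{prop:translates} gives a fixed
$0<\delta<1$ such that $|\Bohr(Y+Q_j,\delta)|\le p^\varepsilon$ for all large
$j$. We bound this Bohr set from below.

Fix a small $\eta>0$. Choose a large $j$ and an internal $Y_0\subseteq Y$ of
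size at most $\eta N$ such that every $x\in Y\setminus Y_0$ is isolated and has
a relation
\[
 kx=u_1+\dots+u_k+q_x,\qquad q_x\in Q_j.
\]
Select these relations internally, and draw arrows from $x$ to the $u_i$. No
finite nonempty subset of $Y\setminus Y_0$ is closed under the arrows. Indeed,
order the torsion-free quotient by $\Gamma$. At the largest element $x$ of
such a subset, all $u_i$ would be congruent to $x$, and hence equal to $x$.

Choose $t$ with $(1-\eta)^t\le\eta$. Within $t$ steps, each vertex reaches
either $Y_0$ or at least $t$ vertices. Add to $Y_0$ a random sample of $Y$ of
density $\eta$, and then all vertices that still fail to reach the set within
$t$ steps. For some outcome this gives a set $Y_1$, with $|Y_1|\le3\eta N$,
that every vertex reaches within $t$ steps.

Consider the walk that moves from $x$ to $u_i$ for a uniform $i\in[k]$. It
hits $Y_1$ in expected time at most $tk^t$. Let $P$ be its transition matrix
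restricted to $Y\setminus Y_1$. Its spectral radius is less than one, and
\[
 \log\det(1-P)=-\sum_{r\ge1}\frac{\operatorname{tr}P^r}r\le0.
\]
The integer matrix $k(1-P)$ therefore has determinant in $(0,k^{|Y|}]$. Its
kernel on $(\R/\Z)^{Y\setminus Y_1}$ has at most $k^{|Y|}$ elements.

At least $p^{1-o(1)}(\delta/4)^{3\eta N}$ elements $\xi$ satisfy
$\norm{\xi y}\le\delta/4$ on $Y_1$ and $\norm{\xi q}\le\ee^{-\ell^2}$ on $Q_j$.
For such a $\xi$, let $\phi(g)\in(-1/2,1/2]$ represent $\xi g/p$. Let
$f:Y\to\R$ solve
\[
 f=\phi\ \text{ on }Y_1,\qquad
 kf(x)=\sum_if(u_i)+\phi(q_x)\ \text{ on }Y\setminus Y_1.
\]
The hitting-time bound gives $|f|\le\delta/4+o(1)$. The vector $\phi-f$,
reduced modulo $1$, lies in the kernel above. If two values of $\xi$ give the
same kernel element, their difference lies in $\Bohr(Y+Q_j,\delta)$. Hence
\[
 p^\varepsilon\ge p^{1-o(1)}(\delta/4)^{3\eta N}k^{-|Y|}.
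\]
Let $\eta\to0$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The edge density}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove~\eqref{eq:goal} by considering the possible values of $\rho$.

\step{Step 1: the graph has positive density.} Suppose that $\rho=0$. Then $C$
is independent, and $n_0=o(N^2)$ because the pairs $(x_\sigma,y_\sigma)$ are
edges. Put $r=n_0/N$, and define $V_j$ as in Lemma~\ref{lem:vertex}, with
$I=C$. We claim that for each $j$,
\begin{equation}\label{eq:few}
 V_j\subseteq V'_j+2Q_{j+2}\quad\text{for an internal }V'_j\subseteq C
 \text{ with }|V'_j|=O_j(r).
\end{equation}

To prove this, use decompositions with error in $Q_1$. Let
$u\in V_j\setminus Q_{j+2}$. At least $N/(2j)$ of the elements $x$ counted for
$u$ lie outside $D(u)\cup\{0\}$ and are $Q_{j+3}$-isolated in $C$. They give
distinct $\sigma\in B$ with $u+x-x_\sigma-y_\sigma\in Q_{j+1}$.
By~\eqref{eq:kernel}, $u$ is within $Q_{j+2}$ of a subsum of
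$x_\sigma+y_\sigma$. This subsum is not empty, as $u\notin Q_{j+2}$, and not
full, as $x\notin Q_{j+3}$. So $u+Q_{j+2}$ contains at least $N/(2j)$ of the
$2n_0$ terms $x_\sigma,y_\sigma$. A maximal subset of $V_j$ with disjoint
translates of $Q_{j+2}$ now gives~\eqref{eq:few}.

By Lemma~\ref{lem:switch}(3), for almost every $\sigma$ one of
$x_\sigma,y_\sigma$ has a neighbourhood of measure at least $1/2$. Hence, for
some $j$, we can choose new decompositions with $y_\sigma\in V'_j$ on an
internal set of positive measure. On the isolated elements of that set,
$x_\sigma$ takes each value $O(r)$ times. Its law is thus at most a constant
multiple of $\lambda$. Lemma~\ref{lem:vertex} and~\eqref{eq:few} give
$A\subseteq C+V+Q_j$ for some $j$ and some $V$ with $|V|=O(r)$.

Put $M=L/r$. Since $r^2=o(n_0)$, we have $M\to\infty$. Also $M\le L^{1/10}$ and
$N=n_0/r\le ML$. For any fixed $\gamma$, the box principle gives
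\[
 |\Bohr(V+Q_j,M^{-\gamma})|\ge p^{1-o(1)}(2M^\gamma)^{-O(L/M)}=p^{1-o(1)}.
\]
This contradicts Proposition~\ref{prop:translates}.

\step{Step 2: relations at a typical vertex.} We now have $\rho>0$.
By~\eqref{eq:count}, $n_0\asymp N^2$ and $N=O(L)$. Null sets of edges therefore
correspond to null subsets of $B$. In particular, almost every edge represents
an isolated element of $B$. By Lemma~\ref{lem:switch}(3), the non-neighbours of
almost every vertex form an independent set. Since $C$ is not independent,
almost every vertex has a neighbourhood of positive measure.

For almost every triple $(x,y,z)$, the splitting rule divides the terms of any
congruence
\begin{equation}\label{eq:triple}
 2x+y+z\equiv u_1+u_2+u_3+u_4
\end{equation}
into three groups, with sums congruent to $2x$, $y$ and $z$. The last two are
nonempty. Either the first group, padded with zeros, is a $2$-relation for $x$,
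or the four terms are $x,x,y,z$.

Let $F$ be the set of vertices with no $2$-relation in $C$. For almost every
$x\in F$ we draw three conclusions.
\begin{enumerate}
\item[(a)] Repair $(x+y)+(x+z)$, for almost any two neighbours $y,z$ of $x$.
The brackets must be $x+x$ and $y+z$. So $x\sim x$, and almost any two
neighbours of $x$ are adjacent.
\item[(b)] Repair $(x+x)+(y+z)$, for almost any edge $(y,z)$. The brackets must
be $x+y$ and $x+z$. So $x$ is adjacent to almost every vertex.
\item[(c)] Repair $(x+x)+(x+y)$, for almost any neighbour $y$, and split off
$y$. This writes $3x$ as a sum of at most three vertices. They cannot be
$x,x,x$, since one bracket would then be congruent to $x+y$. So $x$ has a
$3$-relation.
\end{enumerate}
By (a) and (b), $F$ is null unless $\rho=1$.

\step{Step 3: density at least $2/5$.} A $2$-relation becomes a $3$-relation on
adding $x$. So almost every vertex has a $3$-relation. If $\rho=1$, then
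Lemma~\ref{lem:det} with $Y=C$ and~\eqref{eq:count} give~\eqref{eq:goal}. If
$2/5\le\rho<1$, we may take $k=2$ instead, and
\[
 \lim\frac n{L^2}\ge\frac1{5(\log2)^2}>0.416.
\]

\step{Step 4: density below $2/5$.} In this case the non-neighbours of some
vertex form an independent set of measure greater than $3/5$. By countable
exhaustion, enlarge it to an independent set $I$ that is maximal up to null
sets. We may take $I$ internal. Put $\beta=\lambda(I)<1$. For almost every
$y\in I$, the set of non-neighbours is independent and contains almost all of
$I$. By maximality, $y$ is adjacent to almost all of $C\setminus I$. Hence
$2\beta(1-\beta)\le\rho<2/5$, which implies $\beta/(1-\beta)>2.6$.

Order the decompositions so that $x_\sigma\in I$ whenever one of the two terms
lies in $I$. Lemma~\ref{lem:vertex} applies, and $V_j\cap I$ is null because $I$
is independent. The set $Y=(C\setminus I)\cup V_j$ therefore satisfies
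\[
 0\in Y,\qquad\lambda(Y)=1-\beta,\qquad A\subseteq C+Y+Q_j.
\]
By~\eqref{eq:count}, $n\ge(2.6-o(1))|Y|^2$. Since $2.6/(\log12)^2>0.421$, it
remains to show that
\begin{equation}\label{eq:twelve}
 |Y|\log12\ge(1-o(1))L.
\end{equation}
Put $I'=I\setminus(2Y+\Gamma)$.

Suppose first that $I'$ is null. For every $\eta>0$ there are a set $Z$ with
$|Z|\le\eta L$ and an index $j$ such that $A\subseteq3(Y\cup Z)+Q_j$. Fix
$\delta<1/12$. By rectification, no $\xi\ne0$ has $\norm{\xi y}\le\delta$ on
$Y\cup Z$ and $\norm{\xi q}\le\ee^{-\ell^2}$ on $Q_j$. The box principle gives
$p^{1-o(1)}\delta^{|Y|+\eta L}\le1$. Letting $\eta\to0$ and $\delta\to1/12$
proves~\eqref{eq:twelve}.

Suppose finally that $\lambda(I')>0$. For almost every $x\in Y$ and almost
every $y,z\in I'$, we have $x\sim y$, $x\sim z$ and $y\not\sim z$. Repair
$(x+y)+(x+z)$. Since $B\subseteq Y+C+\Gamma$, we can write the brackets with
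$u_1,u_3\in Y$. In the splitting of~\eqref{eq:triple}, the groups for $y$ and
$z$ must each contain one of $u_2,u_4$, because $y,z\notin2Y+\Gamma$. So the
group for $2x$ lies in $Y$. The four terms are not $x,x,y,z$, as that would
give $y\sim z$. Thus $x$ has a $2$-relation in $Y$. Lemma~\ref{lem:det} gives
$|Y|\log2\ge(1-o(1))L$, which implies~\eqref{eq:twelve}.
\end{proof}

Sections~\ref{sec:samples} and~\ref{sec:lower} rely on each element having two
summands. For $K\ge7$ the corresponding object is a hypergraph, and the two
bounds in Theorem~\ref{thm:K} still differ by a factor $(\log p)^{o(1)}$.

\begin{question}
Let $d\ge3$ and $\binom{2d-2}{d-1}<K\le\binom{2d}d$. Is
$m_K(p)\gg_K(\log p)^d$?
\end{question}

\appendix
\section{An upper construction for every multiplicity}\label{app:upper}
A nonempty set $C\subseteq\F_p$ is \emph{balanced} if each $x\in C$ satisfies
$2x=u+v$ for some distinct $u,v\in C$. Nedev~\cite{Nedev} constructed balanced
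sets of size $(1+o(1))\log_2p$. Bedert~\cite{Bedert} showed that the sumset of a
balanced set has no unique sums. We extend this to longer sums, with the full
count of representations. Since $|dC|\le\binom{|C|+d-1}d$, the following
proposition proves the upper bound of Theorem~\ref{thm:K}.

\begin{proposition}
Fix $d\ge1$. If $p$ is large and $C\subseteq\F_p$ is balanced, then $A=dC$ is
$\binom{2d}d$-rich.
\end{proposition}
\begin{proof}
Let $s\in A+A$, and suppose that $Z=\{z\in A:s-z\in A\}$ has fewer than
$\binom{2d}d$ elements. In a representation $s=x_1+\dots+x_{2d}$ by elements of
$C$, every sum of $d$ terms lies in $Z$. Thus $x_1-x_i\in Z-Z$. The identity
$2dx_1=s+\sum_i(x_1-x_i)$ shows that only $O_d(1)$ elements of $C$ occur in such
representations. By the box principle, we may dilate so that all of them lie in
$(-p/4d,p/4d)$. Equalities between sums of at most $2d$ of them then hold
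in $\Z$.

Write each representation in decreasing order, and choose the lexicographically
largest. Its terms are distinct. Otherwise we could replace $x,x$ by $u,v$ with
$u>x$ and obtain a larger representation.

Suppose that two different $d$-element sets of its terms have the same sum.
Cancelling common terms gives disjoint nonempty sets $I,J$ with equal sizes and
equal sums. Say $I$ contains the largest element of $I\cup J$. Replacing $J$ by
a second copy of $I$ again gives a larger representation. So the $\binom{2d}d$
sums of $d$ terms are distinct. They all lie in $Z$, a contradiction.
\end{proof}

\end{document}
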